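\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\dg}{\partial_\infty\Gamma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SO}{\mathsf{SO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{notation}{Notation}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Hitchin representations along flat differentials]
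{Degenerations of Hitchin representations along flat differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A holomorphic $n$-differential determines a ray of Hitchin representations
into $\PSL(n,\R)$. We compute the growth rate, along this ray, of every
eigenvalue of every element: it is an explicit sum over the saddle connections
of a flat geodesic. This extends a theorem of Loftin--Tamburelli--Wolf from
$n=3$ to all $n$, and the same formula holds in every split simple Lie group.
The zeros of the differential are crossed by means of a reverse triangle
inequality for positively ratioed representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be the fundamental group of a closed oriented surface $S$ of genus at
least two, and let $G$ be a connected split real simple Lie group with trivial
centre. The Hitchin component of the character variety of $\G$ in $G$ has two
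very different descriptions. Given a complex structure on $S$, Hitchin
\cite{Hit} identified it with a vector space of holomorphic differentials.
Labourie \cite{Lab06} and Fock--Goncharov \cite{FG} described its points
through their boundary maps, which are positive. To pass from the
differentials to the representation one has to solve a nonlinear elliptic
system, and no formula for the holonomy is available. One expects a formula to
appear at infinity: when the differentials are large, the growth of the
holonomy should be given by integrals of eigenvalues of the Higgs field. This
is the point of view of Katzarkov--Noll--Pandit--Simpson \cite{KNPS}.

For $\PSL(2,\R)$ such a formula is due to Wolf \cite{Wol}. In higher rank the
basic test case is a ray of differentials of top degree, which for $\PSL(n,\R)$
are $n$-differentials. The answer is known for paths that \emph{avoid the
zeros} of the differential, by work of Loftin \cite{Lof} for $n=3$ and of
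Collier--Li \cite{CL} for all $n$; Mochizuki \cite{Moc} and Sagman--Smillie
\cite{SS} treat much more general Higgs bundles. This does not determine the
length spectrum, because the flat geodesic in a homotopy class usually runs
through zeros, and at each zero the leading terms might cancel. Loftin
conjectured that for $n=3$ they never do. The conjecture was proved by
Loftin--Tamburelli--Wolf \cite{LTW}, using the Stokes data of polynomial affine
spheres, and again by Reid \cite{Rei}, using a Finsler metric on convex
projective surfaces. To our knowledge the corresponding problem was open for
all $n\geq 4$, and for all other split groups of higher rank.

In this paper we solve it for every $G$. We need some notation. Let $\fa$ be a
Cartan subspace, $W$ the Weyl group, and $H^+$ the representative of $H\in\fa$
in the closed Weyl chamber $\fa^+$. We write $\lambda:G\to\fa^+$ for the Jordan
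projection and $\mu$ for the $\fa^+$-valued distance on the symmetric space
$G/K$. Choose homogeneous generators $P_i$, of degrees $k_i$, of the ring of
invariant polynomials. Let $X$ be a complex structure on $S$. A Hitchin
representation admits an equivariant harmonic map $f$ from the universal cover
of $X$ to $G/K$, whose \emph{Higgs field} $\varphi$ is the $(1,0)$-part of
$df$. Hitchin's parametrization sends the representation to
\[
b=(P_i(\varphi))_i\in\mathcal B(X):=\bigoplus_i H^0(X,K_X^{k_i}).
\]
For $t>0$ we set $t\cdot b=(t^{k_i}b_i)_i$.

\begin{defn}\label{d.flat}
Let $q\neq0$ be a holomorphic $m$-differential on $X$, and let
$\zeta\in\fa\otimes\C$ satisfy $e^{2\pi i/m}\zeta\in W\zeta$. Then
$P_i(\zeta)=0$ unless $m$ divides $k_i$, so that
\[
b(q,\zeta):=\big(P_i(\zeta)\,q^{k_i/m}\big)_i
\]
is a point of $\mathcal B(X)$. Such points are called \emph{flat}, and
\emph{regular} if no root vanishes on $\zeta$. For a tangent vector $v$ and a
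\emph{natural coordinate} $z$, one in which $q=dz^m$, we set
\[
F(v):=\big(2\re(\zeta\,dz(v))\big)^+\in\fa^+.
\]
This does not depend on the natural coordinate.
\end{defn}

Every point $(0,\dots,0,q)$ with $q\neq0$ of top degree is regular and flat:
take for $\zeta$ a suitable eigenvector of a Coxeter element \cite{Kos}. The
metric $|q|^{2/m}$ is flat, with cone points at the zeros of $q$. We denote by
$\g_q$ a closed geodesic of this metric representing $\g\in\G$, and by $[p,p']$
the geodesic between two points of the universal cover $Y$.

\begin{thmA}\label{t.A}
Let $X_j\to X$ be complex structures on $S$, and let $b_j\in\mathcal B(X_j)$ and
$t_j\to\infty$ be such that $t_j^{-1}\cdot b_j$ converges to a regular flat
point $b(q,\zeta)$. Let $\rho_j$ be the Hitchin representation with parameters
$b_j$, and $f_j$ its harmonic map. Then:
\begin{enumerate}
\item For every non-trivial $\g\in\G$,
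\[
\lim_{j\to\infty}\frac1{t_j}\lambda(\rho_j(\g))=\int_{\g_q}F.
\]
\item Locally uniformly in $p,p'\in Y$,
\[
\lim_{j\to\infty}\frac1{t_j}\mu(f_j(p),f_j(p'))=\int_{[p,p']}F.
\]
\end{enumerate}
\end{thmA}

For example, let $\rho_t$ be the Hitchin representation into $\PSL(n,\R)$ whose
Higgs field has characteristic polynomial $x^n-t^nq$. If $\g_q$ consists of
straight segments $s$, of length $|s|$ and of argument $\theta_s$ in a natural
coordinate, then
\begin{equation}\label{e.sln}
\lim_{t\to\infty}\frac1t\lambda(\rho_t(\g))
=\sum_s\Big(2|s|\cos\big(\theta_s+\tfrac{2\pi k}{n}\big)\Big)^+_{k=1,\dots,n}.
\end{equation}

By (1), Hitchin's parametrization extends continuously to the regular flat
points at infinity, with values in Parreau's compactification \cite{Par}. By
(2), the limiting harmonic map to a Euclidean building does not fold
(Corollary \ref{c.building}). In rank two, pairs of a complex structure and a
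differential of top degree parametrize the whole Hitchin component
\cite{Lab17}, so Theorem \ref{t.A} covers every ray of that parametrization,
including for $\mathsf{PSp}(4,\R)$ and $\mathsf G_2$. We do not treat rays whose
limit is not flat; see Section \ref{s.open}.

\medskip
The only property of Hitchin representations that enters the proof is the
positivity of their cross ratios. Theorem \ref{t.A} is deduced from the
following statement, whose terms are defined in Section \ref{s.prelim}. It also
applies to maximal representations into groups of tube type, and to all other
$\Theta$-positive representations (Theorem \ref{t.theta}).

\begin{thmA}\label{t.B}
Let $\rho_j:\G\to\SL(d,\R)$ be positively ratioed representations, with
equivariant harmonic maps $f_j$ that are asymptotically flat of type
$(q,\zeta)$ at scale $t_j$. Assume that there are only finitely many critical
directions. Then, for all $p,p'\in Y$ and all non-trivial $\g\in\G$,
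\[
\lim_{j\to\infty}\frac1{t_j}\mu_1(f_j(p),f_j(p'))=\int_{[p,p']}F_1,
\qquad
\lim_{j\to\infty}\frac1{t_j}\lambda_1(\rho_j(\g))=\int_{\g_q}F_1 .
\]
\end{thmA}

\subsection*{Ideas in the proofs}
The main idea comes from the work of Beyrer--Pozzetti on limits of positively
ratioed representations \cite[Section 3.1]{BP}. They observe that, when a cross
ratio is at least one, transversality of the two pairs in the denominator
forces transversality of the two pairs in the numerator, also in a limit. A
small supply of transverse pairs therefore generates many others. They use this
for convergent sequences of representations. Our sequences diverge, and we use
it at exponential scale: a pair counts as transverse if its angle, seen from
$f_j(p)$, is $e^{o(t_j)}$. Cancellation at a zero of $q$ is a loss of
transversality in this sense. Iterating their observation gives a reverse
triangle inequality (Proposition \ref{p.reverse}).

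The initial supply of transverse pairs comes from closed flat geodesics that
miss the zeros, where the holonomy is under control (Proposition
\ref{p.periodic}). Such geodesics are dense in the unit tangent bundle. Given a
geodesic through several zeros, we tilt each of its straight pieces slightly to
the right and approximate the result by a closed geodesic. Since the cone
angles exceed $2\pi$, the tilts can be chosen so that the lines obtained are
disjoint (Lemma \ref{l.ladder}). Their endpoints are then in the cyclic order
required by the reverse triangle inequality. Near the zeros we need nothing
beyond a Lipschitz bound.

\subsection*{Structure of the paper}
Section \ref{s.prelim} collects the results that we quote. Section
\ref{s.reverse} contains the reverse triangle inequality, and Section
\ref{s.away} the estimates away from the zeros. Theorem \ref{t.B} is proved in
Section \ref{s.through} and Theorem \ref{t.A} in Section \ref{s.positive}.
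Section \ref{s.ex} gives two examples and a question.

\section{Preliminaries}\label{s.prelim}

\subsection{Notation}\leavevmode

\noindent\emph{The surface}
\begin{itemize}
\item $Y$ is the universal cover of $S$, and $\dg$ its circle at infinity.
\item $\dist_0$ is the distance on $Y$ defined by a fixed smooth metric on $S$.
\item $X_j\to X$ means that the complex structures converge smoothly, and
differentials converge as tensors on $S$. The normalized uniformizations of $Y$
then converge smoothly on compact sets. So any $X$-holomorphic coordinate $z$
on a domain of $Y$ is, on compact subsets, a smooth limit of $X_j$-holomorphic
coordinates $z_j$.
\end{itemize}

\noindent\emph{The space of norms}
\begin{itemize}
\item $\X=\SL(d,\R)/\SO(d)$. The point $o=g\SO(d)$ defines the norm
$\|v\|_o=\|g^{-1}v\|$ on $\R^d$. Dual norms and operator norms are denoted in
the same way.
\item For $o=g\SO(d)$ and $o'=g'\SO(d)$, the vector
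$\mu(o,o')=(\mu_1,\dots,\mu_d)$ lists the logarithms of the singular values of
$g^{-1}g'$, in decreasing order. The Riemannian distance is $\dist=|\mu|$, and
\[
e^{\mu_1(o,o')}=\max_{v\neq0}\frac{\|v\|_o}{\|v\|_{o'}},\qquad
e^{(\mu_1+\dots+\mu_k)(o,Ao)}=\|\wedge^kA\|_o .
\]
\item A tangent vector at $o$ is a traceless $o$-self-adjoint endomorphism $Z$,
the velocity of $s\mapsto e^{sZ}o$. The decreasing list of its eigenvalues is
$Z^+$.
\item Each sum $\mu_1+\dots+\mu_k$ satisfies the triangle inequality. Between
the ends of a smooth path $c$ it is at most the integral of the sum of the
first $k$ entries of $(c')^+$.
\item $\lambda(A)=(\lambda_1,\dots,\lambda_d)$ lists the logarithms of the
moduli of the eigenvalues of $A$, in decreasing order.
\end{itemize}

\subsection{Positively ratioed representations}
Let $\rho:\G\to\SL(d,\R)$ be $1$-Anosov. It has equivariant boundary maps
$\xi:\dg\to\mathbb P(\R^d)$ and $\xi^*:\dg\to\mathbb P((\R^d)^*)$, and
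$\xi^*(y)$ does not vanish on $\xi(x)$ when $x\neq y$. For $\g\neq1$ the matrix
$\rho(\g)$ has a single eigenvalue of maximal modulus, which is simple. Its
eigenline is $\xi(\g^+)$, and the invariant complement is $\ker\xi^*(\g^-)$.

\begin{defn}[{cf. \cite{MZ,BP}}]
The representation $\rho$ is \emph{positively ratioed} if, for all $x,y,y',x'$
in this cyclic order (for either orientation of $\dg$), and all $v\in\xi(x)$,
$v'\in\xi(x')$, $\eta\in\xi^*(y)$, $\eta'\in\xi^*(y')$,
\begin{equation}\label{e.pos}
|\eta'(v)|\,|\eta(v')|\geq|\eta(v)|\,|\eta'(v')|.
\end{equation}
\end{defn}
If $x=x'$ or $y=y'$, then \eqref{e.pos} still holds, as an equality.

Let $G$ be a connected real simple Lie group with trivial centre, and $\alpha$
a simple restricted root with fundamental weight $\omega_\alpha$. There is an
irreducible representation $\tau_\alpha:G\to\SL(d_\alpha,\R)$ whose highest
weight is a positive multiple $c_\alpha\omega_\alpha$ and has multiplicity one.
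For $H\in\fa^+$ the two largest eigenvalues of $d\tau_\alpha(H)$ are
\begin{equation}\label{e.weights}
c_\alpha\omega_\alpha(H)\quad\text{and}\quad c_\alpha\omega_\alpha(H)-\alpha(H);
\end{equation}
see \cite[Section 3]{GGKW}. We refer to \cite{GW,GLW} for $\Theta$-positive
representations. Hitchin representations are $\Theta$-positive with $\Theta$
the set of all simple roots \cite{FG}. We use only the following property.

\begin{thm}[{\cite[Theorem A]{GLW}, \cite[Theorem A]{BGLPW}}]\label{t.cr}
If $\rho:\G\to G$ is $\Theta$-positive and $\alpha\in\Theta$, then
$\tau_\alpha\circ\rho$ is $1$-Anosov and positively ratioed.
\end{thm}
For $\PSL(n,\R)$ this goes back to Labourie \cite{Lab06,Lab07} and
Martone--Zhang \cite{MZ}.

\subsection{Harmonic maps}
Let $f$ be a harmonic map from a domain $U\subset\C$ to $\X$, with Higgs field
$\varphi=\Phi\,dz$. Thus $\Phi$ is a field of endomorphisms of $\C^d$, and
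$df(u)=u\Phi+\bar u\Phi^*$ for $u\in\C$. Let $\nabla$ be the pull-back of the
Levi-Civita connection. Hitchin's equations read $\nabla_{\bar z}\Phi=0$ and
$[\nabla_z,\nabla_{\bar z}]=-[\Phi,\Phi^*]$. They give the Bochner formula
\begin{equation}\label{e.bochner}
\partial_z\partial_{\bar z}|\Phi|^2=|\nabla_z\Phi|^2+|[\Phi,\Phi^*]|^2 .
\end{equation}
We also need Simpson's a priori estimate.

\begin{thm}[{\cite{Sim}, \cite[Section 2.1]{Moc}}]\label{t.simpson}
For every compact $U'\subset U$ there is a constant $C=C(d,U,U')$ with the
following property. If $t\geq1$ and all eigenvalues of $\Phi$ have modulus at
most $t$ on $U$, then $|\Phi|\leq Ct$ on $U'$.
\end{thm}

Let $q\neq0$ be a holomorphic $m$-differential on $X$. Let $\zeta\in\C^d$ have
sum zero, and assume that multiplication by $e^{2\pi i/m}$ permutes its
entries. As in Definition \ref{d.flat}, let $F(v)=(F_1(v),\dots,F_d(v))$ be the
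decreasing list of the numbers $2\re(\zeta_k\,dz(v))$. A direction is
\emph{critical} if $F_1=F_2$ on it. In a natural coordinate the set of critical
directions is closed and does not depend on the point.

\begin{defn}
Let $X_j\to X$ and $t_j\to\infty$. Let $f_j:Y\to\X$ be $\rho_j$-equivariant and
harmonic for $X_j$, with Higgs field $\varphi_j$. The maps $f_j$ are
\emph{asymptotically flat of type $(q,\zeta)$ at scale $t_j$} if, for every
$k\geq1$,
\[
t_j^{-k}\tr(\varphi_j^k)\longrightarrow(\zeta_1^k+\dots+\zeta_d^k)\,q^{k/m}
\]
uniformly on $S$. The right hand side is zero when $m$ does not divide $k$.
\end{defn}

\subsection{Flat surfaces}
The metric $|q|^{2/m}$ has cone angle $2\pi(1+k/m)>2\pi$ at a zero of order
$k$. Hence $Y$ is a CAT(0) plane, and every non-trivial element of $\G$ has an
axis \cite{BH}. A geodesic is a union of straight segments which, at each zero,
make an angle at least $\pi$ on both sides. A \emph{periodic line} is an
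oriented geodesic line in $Y$ that contains no zero and covers a closed
geodesic of $S$.

\begin{thm}[{\cite{BGKT}; see also \cite{Vor}}]\label{t.dense}
The unit vectors tangent to periodic lines are dense in the unit tangent bundle
of the complement of the zeros in $Y$.
\end{thm}

The references treat abelian differentials. The general case follows by passing
to a finite branched cover on which $q$ is the $m$-th power of an abelian
differential. The zeros of the latter are exactly the preimages of the zeros of
$q$.

\section{A reverse triangle inequality}\label{s.reverse}

This section contains our only use of positivity.

\begin{defn}
Pairs $(x_1,y_1),\dots,(x_N,y_N)$ of distinct points of $\dg$ form a
\emph{ladder} if the closed arcs $I_i$ running counterclockwise from $x_i$ to
$y_i$ satisfy $I_1\supset I_2\supset\dots\supset I_N$.
\end{defn}

\begin{prop}\label{p.reverse}
Let $\rho$ be positively ratioed and let $(x_i,y_i)_{1\leq i\leq N}$ be a
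ladder. Choose $v_i\in\xi(x_i)$ and $\eta_i\in\xi^*(y_i)$ with $\eta_i(v_i)=1$.
Then, for all $o_0,\dots,o_N\in\X$,
\[
\mu_1(o_0,o_N)\geq-\sum_{i=1}^N\log\big(\|\eta_i\|_{o_{i-1}}\|v_i\|_{o_i}\big).
\]
\end{prop}

\begin{proof}
The points $x_i,y_1,y_{i+1},x_{i+1}$ are in clockwise order, except that
possibly $x_i=x_{i+1}$ or $y_1=y_{i+1}$. So \eqref{e.pos} gives
\[
|\eta_{i+1}(v_i)|\,|\eta_1(v_{i+1})|\geq|\eta_1(v_i)|\,|\eta_{i+1}(v_{i+1})|
=|\eta_1(v_i)|.
\]
Starting from $\eta_1(v_1)=1$, we obtain by induction
\[
|\eta_1(v_N)|\prod_{i=1}^{N-1}|\eta_{i+1}(v_i)|\geq1 .
\]
Bound $|\eta_1(v_N)|$ by the product of the norms at $o_0$, and
$|\eta_{i+1}(v_i)|$ by the product of the norms at $o_i$. After regrouping,
\[
\frac{\|v_N\|_{o_0}}{\|v_N\|_{o_N}}
\prod_{i=1}^N\|\eta_i\|_{o_{i-1}}\|v_i\|_{o_i}\geq1 .
\]
The first factor is at most $e^{\mu_1(o_0,o_N)}$.
\end{proof}

\begin{remark}
Since $\eta_i(v_i)=1$, we always have
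$-\log(\|\eta_i\|_{o_{i-1}}\|v_i\|_{o_i})\leq\mu_1(o_{i-1},o_i)$. If each of
these inequalities is nearly an equality, then by Proposition \ref{p.reverse}
so is the triangle inequality for $o_0,\dots,o_N$.
\end{remark}

\section{Away from the zeros}\label{s.away}

We first compute the limit of the distances along straight segments, and then
the behaviour of the top eigenline along periodic lines. Much sharper estimates
along segments can be found in \cite{CL,Moc,SS}. We include a short proof of
the weak form that we need, since it has to allow repeated eigenvalues and a
varying complex structure.

\begin{notation}
In this section and the next, the maps $f_j$ are asymptotically flat of type
$(q,\zeta)$ at scale $t_j$. We write
\[
D^j(p,p')=t_j^{-1}\mu(f_j(p),f_j(p')),\qquad \|\cdot\|_p=\|\cdot\|_{f_j(p)} .
\]
\end{notation}

\subsection{Straight segments}

\begin{lem}\label{l.lip}
There is $C_0$ such that $|D^j(p,p')|\leq C_0\dist_0(p,p')$ for all $p,p'$ and
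all large $j$. In particular the functions $D^j$ are equicontinuous.
\end{lem}

\begin{proof}
Cover $S$ by finitely many discs with coordinates $z_j\to z$. On each of them
the traces of the powers $\Phi_j^k$ are $O(t_j^k)$, so the eigenvalues of
$\Phi_j$ are $O(t_j)$. Apply Theorem \ref{t.simpson} on smaller discs that
still cover $S$.
\end{proof}

\begin{prop}\label{p.segment}
If the interior of $[p,p']$ contains no zero of $q$, then
$D^j(p,p')\to\int_{[p,p']}F$.
\end{prop}

\begin{proof}
By equicontinuity we may assume that $p$ and $p'$ are not zeros either. A
natural coordinate $z$ identifies a neighbourhood of $[p,p']$ with a rectangle.
Write $z(p)=w$ and $z(p')=w+u$, so that $\int_{[p,p']}F=F(u)$. Choose
$X_j$-holomorphic coordinates $z_j\to z$, and use them to regard $f_j$ as a
harmonic map on a fixed rectangle $U\supset[w,w+u]$. The fields
$\Psi_j=\Phi_j/t_j$ are uniformly bounded on $U$. Their characteristic
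polynomials converge uniformly to $\prod_k(x-\zeta_k)$.

\smallskip
\textbf{Step 1: integral estimates.}
Let $\chi\geq0$ be smooth with compact support in $U$. By \eqref{e.bochner},
\begin{equation}\label{e.int}
\int\chi\Big(|\nabla_z\Psi_j|^2+t_j^2\,|[\Psi_j,\Psi_j^*]|^2\Big)
=\int(\partial_z\partial_{\bar z}\chi)\Big(|\Psi_j|^2-\sum_k|\zeta_k|^2\Big).
\end{equation}
The right hand side is bounded, so $[\Psi_j,\Psi_j^*]\to0$ in $L^2_{\rm loc}$.
A normal matrix with characteristic polynomial $\prod_k(x-\zeta_k)$ is
unitarily conjugate to $\diag(\zeta)$. By compactness of bounded sets of
matrices, the distance from $\Psi_j$, written in a unitary frame, to the
unitary conjugacy class of $\diag(\zeta)$ tends to zero locally in measure. As
$\Psi_j$ is bounded, it follows that
\[
|\Psi_j|^2\to\sum_k|\zeta_k|^2
\quad\text{and}\quad
(u\Psi_j+\bar u\Psi_j^*)^+\to F(u)\qquad\text{in }L^1_{\rm loc}.
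\]
Therefore the right hand side of \eqref{e.int} tends to zero, and
$\nabla_z\Psi_j\to0$ in $L^2_{\rm loc}$.

By Fubini's theorem there are points $w_j\to w$ such that both
$|\nabla_z\Psi_j|$ and $|(u\Psi_j+\bar u\Psi_j^*)^+-F(u)|$ have integral tending
to zero along $[w_j,w_j+u]$. Let $c_j(s)=f_j(w_j+su)$ for $s\in[0,1]$. Its
velocity is $u\Phi_j+\bar u\Phi_j^*$, and its covariant acceleration $c_j''$ is
the sum of $u^2\nabla_z\Phi_j$ and its adjoint. Hence
\begin{equation}\label{e.curve}
\int_0^1\big|t_j^{-1}(c_j')^+-F(u)\big|\,ds\to0,\qquad
t_j^{-1}\int_0^1|c_j''|\,ds\to0 .
\end{equation}

\textbf{Step 2: the distance between the ends.}
Let $D$ be an accumulation point of $t_j^{-1}\mu(c_j(0),c_j(1))$. By Lemma
\ref{l.lip} it suffices to prove that $D=F(u)$. By \eqref{e.curve} each partial
sum of $D$ is at most the corresponding partial sum of $F(u)$. Both vectors
have sum zero, so $D$ lies in the convex hull of the permutations of $F(u)$.

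For a bound in the other direction let $h_j(s)=\frac12\dist(c_j(0),c_j(s))^2$.
Since $\X$ has non-positive curvature,
\[
h_j''\geq|c_j'|^2-\dist(c_j(0),c_j(s))\,|c_j''| .
\]
The distance appearing here is $O(t_j)$. Moreover $h_j(0)=h_j'(0)=0$, so that
$h_j(1)=\int_0^1(1-s)h_j''(s)\,ds$. Dividing by $t_j^2$ and using
\eqref{e.curve}, we get $|D|^2\geq|F(u)|^2$. Euclidean balls are strictly
convex, so $D$ is a permutation of $F(u)$. Both are decreasing, hence they are
equal.
\end{proof}

\subsection{Periodic lines}
The passage from norms to eigenvalues is standard; compare \cite{Par}.

\begin{lem}\label{l.radius}
Let $\g\in\G$, $p\in Y$ and $L\in\R$. If $D^j_1(p,\g p)\to L$ and
$D^j_1(p,\g^dp)\to dL$, then $t_j^{-1}\lambda_1(\rho_j(\g))\to L$.
\end{lem}

\begin{proof}
Let $A=\rho_j(\g)$ and let $r=e^{\lambda_1(A)}$ be its spectral radius. Then
$r\leq\|A\|_p$. By the Cayley--Hamilton theorem,
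\[
\|A^d\|_p\leq\sum_{k=1}^d\binom dk r^k\|A\|_p^{d-k}\leq2^d\,r\,\|A\|_p^{d-1}.
\]
Take logarithms in these two inequalities and divide by $t_j$.
\end{proof}

\begin{prop}\label{p.periodic}
Assume that the $\rho_j$ are $1$-Anosov. Let $\ell$ be a periodic line from
$y\in\dg$ to $x\in\dg$ whose direction is not critical. Choose $v_j\in\xi_j(x)$
and $\eta_j\in\xi_j^*(y)$ with $\eta_j(v_j)=1$. If $p$ precedes $p'$ on $\ell$,
then
\[
\limsup_{j\to\infty}\frac1{t_j}\log\big(\|\eta_j\|_p\|v_j\|_{p'}\big)
\leq-\int_{[p,p']}F_1 .
\]
\end{prop}

\begin{proof}
Let $\g\neq1$ translate $\ell$ forwards, so that $x=\g^+$ and $y=\g^-$. Set
$L=\int_{[p,\g p]}F$. Then $L_1>L_2$, because $\ell$ is not critical. Let
$a_1,\dots,a_d$ be the eigenvalues of $A=\rho_j(\g)$, by decreasing modulus.
Proposition \ref{p.segment} and Lemma \ref{l.radius} give
\[
\|A\|_p=e^{t_j(L_1+o(1))},\qquad |a_1|=e^{t_j(L_1+o(1))},
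\]
\[
|a_1a_2|\leq\|\wedge^2A\|_p=e^{t_j(L_1+L_2+o(1))}.
\]
In particular $|a_2|\leq|a_1|/2$ for large $j$. The spectral projector of $a_1$
is
\[
v_j\otimes\eta_j=\prod_{k=2}^d\frac{A-a_k}{a_1-a_k},
\]
and therefore
\begin{equation}\label{e.transverse}
\|\eta_j\|_p\|v_j\|_p\leq\big(4\|A\|_p/|a_1|\big)^{d-1}=e^{o(t_j)} .
\end{equation}
Now choose $k$ such that $p'\in[p,\g^kp]$. By equivariance,
$\|v_j\|_{\g^kp}=|a_1|^{-k}\|v_j\|_p$. Hence
\[
\frac1{t_j}\log\frac{\|v_j\|_{p'}}{\|v_j\|_p}
\leq D_1^j(p',\g^kp)-\frac k{t_j}\log|a_1| .
\]
The right hand side converges to
$\int_{[p',\g^kp]}F_1-kL_1=-\int_{[p,p']}F_1$. Together with
\eqref{e.transverse} this proves the claim.
\end{proof}

\section{Through the zeros, the proof of Theorem \ref{t.B}}\label{s.through}

We now approximate an arbitrary geodesic by a ladder of periodic lines.

\begin{lem}\label{l.ladder}
Assume that there are finitely many critical directions. Let
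$\sigma=[p_0,p_N]$ be a geodesic, and let $p_1,\dots,p_{N-1}$ be the zeros in
its interior, in order. For every $\delta>0$ there are periodic lines
$\ell_1,\dots,\ell_N$, with $\ell_i$ running from $y_i$ to $x_i$, and points
$u_i$ preceding $u_i'$ on $\ell_i$, such that:
\begin{enumerate}
\item no $\ell_i$ has critical direction;
\item $\dist_0(u_i,p_{i-1})<\delta$, $\dist_0(u_i',p_i)<\delta$, and
$\int_{[u_i,u_i']}F_1>\int_{[p_{i-1},p_i]}F_1-\delta$;
\item the pairs $(x_i,y_i)$ form a ladder.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Step 1: choice of the tilts.}
For $0<i<N$ let $\kappa_i>2\pi$ be the cone angle at $p_i$. Let $\theta_i$ be
the counterclockwise angle at $p_i$ from $[p_i,p_{i-1}]$ to $[p_i,p_{i+1}]$,
that is, the angle on the right of $\sigma$. As $\sigma$ is a geodesic,
$\pi\leq\theta_i\leq\kappa_i-\pi$, and at most one of these is an equality.
Choose successively $e_1,\dots,e_N>0$ such that $e_{i+1}<e_i$ if
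$\theta_i=\pi$, and $e_{i+1}>e_i$ if $\theta_i=\kappa_i-\pi$. Put
$\varepsilon_i=\varepsilon e_i$. For all small $\varepsilon>0$,
\begin{equation}\label{e.angles}
\pi<\theta_i+\varepsilon_i-\varepsilon_{i+1}<\kappa_i-\pi\qquad(0<i<N).
\end{equation}

\textbf{Step 2: choice of the lines.}
Consider the straight line through the midpoint of $[p_{i-1},p_i]$ whose
direction is obtained from that of $\sigma$ by a clockwise rotation of angle
$\varepsilon_i$. The zeros form a discrete set, and none lies in the interior
of $[p_{i-1},p_i]$. So for small $\varepsilon$ this line can be continued,
without meeting a zero, until it has passed to the left of $p_{i-1}$ at one end
and to the right of $p_i$ at the other. Let $u_i$ and $u_i'$ be the feet of the
perpendiculars to it from $p_{i-1}$ and $p_i$. For small $\varepsilon>0$ the
line is not critical, and (2) holds.

Angles at $p_i$ are computed in flat half-discs. The counterclockwise angle
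from $[p_i,p_{i-1}]$ to $[p_i,u_i']$ is $\pi/2-\varepsilon_i$, and the one from
$[p_i,p_{i+1}]$ to $[p_i,u_{i+1}]$ is $\pi/2-\varepsilon_{i+1}$. Thus the
counterclockwise angle from $[p_i,u_i']$ to $[p_i,u_{i+1}]$ equals
$\theta_i+\varepsilon_i-\varepsilon_{i+1}$. By \eqref{e.angles},
\begin{itemize}
\item[$(*)$] the segments $[p_i,u_i']$ and $[p_i,u_{i+1}]$ make an angle larger
than $\pi$ on both sides.
\end{itemize}

Conditions (1), (2) and $(*)$ involve only compact pieces of the lines that
contain no zero, and they persist under small perturbations of these pieces.
The same is true of the fact that the $i$-th line crosses the interior of
$[p_{i-1},p_i]$ transversally, from left to right. By Theorem \ref{t.dense} we
can therefore replace the lines by periodic lines $\ell_i$ with all these
properties. We keep the notation $u_i,u_i'$ for the feet of the perpendiculars.

\smallskip
\textbf{Step 3: consecutive lines are disjoint.}
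Let $z\in\ell_i$ be different from $u_i'$. The triangle $p_i,u_i',z$ has a
right angle at $u_i'$. Since $Y$ is CAT(0), the Euclidean comparison triangle
has an angle at least $\pi/2$ at that vertex, hence an angle less than $\pi/2$
at the vertex corresponding to $p_i$. So the Alexandrov angle
$\angle_{p_i}(u_i',z)$ is less than $\pi/2$. This also holds for $z=u_i'$. In
the same way $\angle_{p_i}(u_{i+1},z)<\pi/2$ for all $z\in\ell_{i+1}$. But
$\angle_{p_i}(u_i',u_{i+1})=\pi$ by $(*)$. The triangle inequality for angles
shows that $\ell_i\cap\ell_{i+1}=\emptyset$.

\smallskip
\textbf{Step 4: the order of the endpoints.}
The intersection $\ell_i\cap\sigma$ is convex, so it consists of the transverse
crossing point alone. Let $H_i$ be the component of $Y\setminus\ell_i$ that
contains $p_N$. It lies to the left of $\ell_i$, so its boundary at infinity is
the counterclockwise arc $I_i$ from $x_i$ to $y_i$. The line $\ell_i$ misses
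$\ell_{i+1}$, and it meets $\sigma$ outside $H_{i+1}$. Hence it misses
$H_{i+1}$. As $H_{i+1}$ is connected and contains $p_N$, we get
$H_{i+1}\subset H_i$. Thus $I_{i+1}\subset I_i$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
Let $p=p_0$ and $p'=p_N$ be distinct, and subdivide $[p,p']$ at the zeros
$p_1,\dots,p_{N-1}$ in its interior. Proposition \ref{p.segment} and the
triangle inequality give
\[
\limsup_j D_1^j(p,p')\leq\int_{[p,p']}F_1 .
\]

For the lower bound fix $\delta>0$ and take the lines of Lemma \ref{l.ladder}.
They do not depend on $j$. Choose $v_{i,j}\in\xi_j(x_i)$ and
$\eta_{i,j}\in\xi_j^*(y_i)$ with $\eta_{i,j}(v_{i,j})=1$. Proposition
\ref{p.reverse}, applied to $\rho_j$ and to the points $o_i=f_j(p_i)$, gives
\[
D_1^j(p,p')\geq-\sum_{i=1}^N\frac1{t_j}
\log\big(\|\eta_{i,j}\|_{p_{i-1}}\|v_{i,j}\|_{p_i}\big).
\]
By Lemma \ref{l.lip}, replacing $p_{i-1}$ by $u_i$ and $p_i$ by $u_i'$ changes
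the $i$-th term by at most $2C_0\delta$. Proposition \ref{p.periodic} then
yields
\[
\liminf_jD_1^j(p,p')\geq\sum_{i=1}^N\int_{[u_i,u_i']}F_1-2NC_0\delta
\geq\int_{[p,p']}F_1-N(2C_0+1)\delta .
\]
Letting $\delta\to0$ proves the first formula.

For the second, let $p$ lie on the axis of $\g$ that covers $\g_q$. Then
$\int_{[p,\g^kp]}F_1=k\int_{\g_q}F_1$ for every $k\geq1$. The first formula
shows that Lemma \ref{l.radius} applies with $L=\int_{\g_q}F_1$.
\end{proof}

\section{Positive representations, the proof of Theorem \ref{t.A}}
\label{s.positive}

Let $G$ be a connected real simple Lie group with trivial centre and with a
$\Theta$-positive structure. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a
Cartan decomposition, with $\fa\subset\mathfrak p$. Take $q$ and $\zeta$ and
define $F$ as in Definition \ref{d.flat}, using the restricted Weyl group.

\begin{thm}\label{t.theta}
Let $X_j\to X$ and $t_j\to\infty$. Let $\rho_j:\G\to G$ be $\Theta$-positive
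representations, with equivariant maps $f_j:Y\to G/K$ that are harmonic for
$X_j$ and have Higgs fields $\varphi_j$. Assume that
\[
t_j^{-k}P(\varphi_j)\longrightarrow P(\zeta)\,q^{k/m}
\]
for every $k\geq 1$ and every homogeneous $K$-invariant polynomial $P$ of degree
$k$ on $\mathfrak p\otimes\C$. Let $\alpha\in\Theta$ be such that $\alpha(F)>0$
in all but finitely many directions. Then
\[
\frac1{t_j}\omega_\alpha\big(\mu(f_j(p),f_j(p'))\big)\to
\int_{[p,p']}\omega_\alpha(F),
\qquad
\frac1{t_j}\omega_\alpha\big(\lambda(\rho_j(\g))\big)\to
\int_{\g_q}\omega_\alpha(F),
\]
for all $p,p'\in Y$ and all non-trivial $\g\in\G$. The first convergence is
locally uniform.
\end{thm}

\begin{proof}
Choose an inner product for which $\tau_\alpha(K)$ is orthogonal and
$d\tau_\alpha(\mathfrak p)$ is symmetric. Then $\tau_\alpha$ induces an
equivariant totally geodesic map $\iota:G/K\to\X$. The maps $\iota\circ f_j$ are
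harmonic, with Higgs fields $d\tau_\alpha(\varphi_j)$. The polynomials
$Z\mapsto\tr(d\tau_\alpha(Z)^k)$ are $K$-invariant. So the maps
$\iota\circ f_j$ are asymptotically flat of type $(q,\zeta')$, where $\zeta'$
lists the values on $\zeta$ of the weights of $\tau_\alpha$, with multiplicity.
This list is permuted by $e^{2\pi i/m}$, because the weights are permuted by
$W$.

Let $F'$ be the function associated with $(q,\zeta')$. By \eqref{e.weights},
\[
F_1'=c_\alpha\omega_\alpha(F),\qquad F_1'-F_2'=\alpha(F).
\]
Thus there are finitely many critical directions. In the same way
\[
\mu_1(\iota(o),\iota(o'))=c_\alpha\omega_\alpha(\mu(o,o')),\qquad
\lambda_1(\tau_\alpha(g))=c_\alpha\omega_\alpha(\lambda(g)).
\]
The representations $\tau_\alpha\circ\rho_j$ are positively ratioed by Theorem
\ref{t.cr}, so both limits follow from Theorem \ref{t.B}. Local uniformity
follows from Lemma \ref{l.lip}.
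\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
Since $G$ is split, the $K$-invariant polynomials on $\mathfrak p\otimes\C$ are
generated by the restrictions of the $P_i$. So the convergence
$t_j^{-1}\cdot b_j\to b(q,\zeta)$ is the convergence assumed in Theorem
\ref{t.theta}. For every root $\beta$ we have $\beta(\zeta)\neq0$, so
$\re(\beta(\zeta)u)$ vanishes for only two unit complex numbers $u$. Hence $F$
lies in the interior of $\fa^+$ in all but finitely many directions. Theorem
\ref{t.theta} therefore applies to every simple root $\alpha$, and the
$\omega_\alpha$ form a basis of $\fa^*$.
\end{proof}

In the setting of Theorem \ref{t.A}, fix $p_0\in Y$ and a non-principal
ultrafilter. The ultralimit of the spaces $(G/K,t_j^{-1}\dist)$, based at
$f_j(p_0)$, is a Euclidean building on which $\G$ acts \cite{Par}. The maps
$f_j$ are $O(t_j)$-Lipschitz, so they induce an equivariant map $f_\infty$ from
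$Y$ to this building.

\begin{cor}\label{c.building}
For every choice of ultrafilter, the $\fa^+$-valued distance from
$f_\infty(p)$ to $f_\infty(p')$ is $\int_{[p,p']}F$. If $m\geq3$, then
$f_\infty$ is injective.
\end{cor}

\begin{proof}
The first claim is Theorem \ref{t.A}(2). If $F$ vanishes in some direction,
then $\zeta$ is a complex multiple of a non-zero vector of $\fa$. The condition
$e^{2\pi i/m}\zeta\in W\zeta$ then forces $m\leq2$. So for $m\geq3$ the
integrand is a non-zero element of the salient cone $\fa^+$ at every point, and
the integral is non-zero when $p\neq p'$.
\end{proof}

\section{Examples and open questions}\label{s.ex}

We make the formula explicit for $n$-differentials, show that it fails without
positivity, and indicate what is left open.

\subsection{Two Finsler lengths determine all the growth rates}
Let $\rho_t$ be as in \eqref{e.sln}. For a straight segment $s$, let
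$\theta^+_s\in[0,\pi/n]$ be the angle between $s$ and the nearest direction on
which $q$ is positive, and let $\theta_s^-=\pi/n-\theta_s^+$. Set
\[
L^\pm(\g)=\sum_{s\subset\g_q}2|s|\cos\theta_s^\pm .
\]
These are lengths for two Finsler metrics whose unit balls, for $n\geq3$, are
regular $n$-gons. Summing $k$ consecutive roots of unity in \eqref{e.sln} gives
\[
\lim_{t\to\infty}\frac1t(\lambda_1+\dots+\lambda_k)(\rho_t(\g))
=\frac{\sin(k\pi/n)}{\sin(\pi/n)}\cdot
\begin{cases}L^+(\g)&k\text{ odd},\\ L^-(\g)&k\text{ even}.\end{cases}
\]
In particular, however large $n$ is, the limits of all the Jordan projections
lie in a single plane of $\fa$. For $n=3$ this is the formula of
\cite{LTW,Rei}, up to normalization.

\subsection{The formula fails without positivity}
Let $n\geq3$, let $\omega\neq0$ be a holomorphic $1$-form, and put
$q=\omega^n$. The diagonal representations
\[
\g\longmapsto\diag\Big(\exp\big(2t\re\big(e^{2\pi ik/n}\textstyle\int_\g\omega
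\big)\big)\Big)_{k=1,\dots,n}
\]
have equivariant harmonic maps into a flat. Their Higgs fields have the same
characteristic polynomial $x^n-t^nq$ as those of the Hitchin representations
$\rho_t$, so Proposition \ref{p.segment} applies to both families, with the
same answer. Yet the diagonal representations are trivial on commutators, while
$L^+(\g)>0$ for every $\g\neq1$. Thus Theorem \ref{t.A} cannot be derived from
the characteristic polynomial and the estimates along straight segments alone.

\subsection{Rays that are not flat}\label{s.open}
Proposition \ref{p.reverse} holds for every Hitchin representation, but the
rest of the proof uses flatness twice. It makes the eigenvalues of the limiting
Higgs field constant in natural coordinates, and it provides a dense set of
periodic lines. For a general point of $\mathcal B(X)$ the convex hull of the
eigenvalues changes shape over the surface, and we have no substitute for
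periodic lines.

\begin{question}
Let $b\in\mathcal B(X)$ be arbitrary, and let $\rho_t$ be the Hitchin
representation with parameters $t\cdot b$. Does $t^{-1}\lambda(\rho_t(\g))$
converge for every $\g\in\G$, and how is the limit read off from the spectral
curve?
\end{question}

\end{document}
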